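\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\vp}{\varepsilon}
\newcommand{\ovl}{\overline}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}{\mathbin{\lrcorner}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}

\begin{document}

\begin{center}
{\bf STEIN NEIGHBORHOOD BASES AND THE SHARP RANGE OF\\
SOBOLEV REGULARITY OF THE $\pmb{\bar\partial}$-NEUMANN PROBLEM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.25in}

\centerline{1. INTRODUCTION}
\medskip

This paper determines how much Sobolev regularity the $\db$-Neumann problem must have on a smooth bounded pseudoconvex domain $\Omega\subset\C^n$ whose closure has a Stein neighborhood basis. Straube [\ref{St}] proved estimates in all Sobolev spaces $W^s$ when the neighborhoods are extremely close to the sublevel sets of the distance to $\ovl\Omega$. As he observed, the worm domains of [\ref{DF}] show that some such hypothesis is needed. Their closures have Stein neighborhood bases when the total winding $w$ is less than $\pi$ ([\ref{BF}], [\ref{Y1}]). But the Bergman projection is unbounded on $W^s$ for $s\ge\pi/w$ ([\ref{Ba}]), and global regularity fails ([\ref{Ch}]).

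These examples suggest that an arbitrary Stein neighborhood basis might still give estimates up to $W^1$. Links between the two subjects have been pursued since (see [\ref{Sa}], [\ref{Z}]), but I know of no published estimate in a fixed $W^s$, $s>0$, under this hypothesis alone. The known estimates come from the inside of the domain. They hold when $s$ is less than half the Diederich--Forn{\ae}ss index ([\ref{BC}]), and for larger $s$ when that index is large, under additional assumptions ([\ref{K2}], [\ref{H}], [\ref{PZ}], [\ref{LS}]).

The answer depends on the dimension: the threshold is $n/(2n-2)$. If $\ovl\Omega$ has any Stein neighborhood basis, then all $\db$-Neumann operators and Bergman projections are bounded on $W^s$ for $0\le s<n/(2n-2)$ (Theorem~\ref{thm1}). For every $n\ge2$ and every $s>n/(2n-2)$ this fails on some domain (Theorem~\ref{thm2}). So the worm domains predict the correct threshold in $\C^2$, but not in higher dimensions, and $1/2$ is the largest exponent that works for all $n$. Section~2 reduces Theorem~\ref{thm1} to three propositions, which are proved in sections 3, 4 and 5. The examples are constructed in section~6.

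We write $N_q$ for the inverse of $\db\db^*+\db^*\db$ on $(0,q)$-forms, and $P_q$ for the orthogonal projection onto the $\db$-closed $(0,q)$-forms. The standard facts about these operators that we use are in [\ref{St2}].
\bigskip

\centerline{2. DOMAINS WITH A STEIN NEIGHBORHOOD BASIS}
\medskip

Smooth means $C^\infty$, and $\|\cdot\|_s$ is the norm of the $L^2$-Sobolev space $W^s$. Following [\ref{Sa}], we call a Stein neighborhood basis \emph{strong} if it consists of the sublevel sets $\{\rho<\vp\}$, $0<\vp\le\vp_0$, of a smooth defining function.

\begin{thm}\label{thm1}
Let $\Omega\subset\C^n$, $n\ge2$, be a smooth bounded pseudoconvex domain whose closure has a Stein neighborhood basis. Then $N_q$, $1\le q\le n$, and $P_q$, $0\le q\le n$, are bounded on $W^s_{(0,q)}(\Omega)$ for
$$0\le s<\frac n{2n-2}.$$
If $\ovl\Omega$ has a strong Stein neighborhood basis, they are also bounded for $s=n/(2n-2)$.
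\end{thm}

\begin{rem}
No uniformity is required of the neighborhoods. For example, $W^{1/2}$-estimates hold whenever $\ovl\Omega$ is polynomially or rationally convex. In $\C^2$ a strong basis gives $W^1$-estimates. The endpoint is not treated here for general bases.
\end{rem}

Fix a smooth defining function $\rho$ on $\C^n$, constant near infinity. Subscripts on functions denote derivatives. For $Z\in\C^n$, a function $f$ and a $(1,0)$-form $\gamma=\sum\gamma_j\,dz_j$, put $f'(Z)=\sum f_jZ_j$, $f''(Z)=\sum f_{j\bar k}Z_j\bar Z_k$, and
$$D\gamma(Z)=\re\sum\frac{\partial\gamma_j}{\partial\bar z_k}Z_j\bar Z_k,\qquad Q(\gamma)(Z)=D\gamma(Z)+|\gamma(Z)|^2 .$$
We often omit the argument $Z$. Let $\nu$ be a smooth $(1,0)$-field with components $\nu_j=\rho_{\bar j}/\sum|\rho_k|^2$ near $b\Omega$, and let $\omega=\sum\rho_{j\bar k}\bar\nu_k\,dz_j$. This is the $(1,0)$-part of D'Angelo's form (see [\ref{BS2}]). Let $\cN$ be the compact set of $(p,Z)$ with $p\in b\Omega$, $|Z|=1$ and $\rho'(Z)=\rho''(Z)=0$.

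A point of $\cN$ minimizes $\rho''(Z)$ under the constraints $\rho=\rho'(Z)=0$. Lagrange multipliers therefore give, on $\cN$,
\begin{equation}\label{lag}
\sum_k\rho_{j\bar k}\bar Z_k=\ovl{\omega(Z)}\rho_j,\qquad
\sum_{k,l}\rho_{jk\bar l}Z_k\bar Z_l=\ovl{\omega(Z)}\sum_k\rho_{jk}Z_k+D\omega(Z)\rho_j .
\end{equation}
(To identify the coefficients, contract with $\nu$ and differentiate $\sum\rho_j\nu_j=1$.) Consider the Hermitian form
$$\cL(z,Z)=\rho''-2\re(\rho'\bar\omega)-\rho\,(D\omega-|\omega|^2)+C_0|\rho'|^2 .$$
On $b\Omega$ it equals $\rho''(Z-\rho'(Z)\nu)+(C_0-\rho''(\nu))|\rho'(Z)|^2$. For large $C_0$ it is thus nonnegative there, and its unit null vectors form $\cN$. By (\ref{lag}), \emph{all first derivatives of $\cL$ in $(z,Z)$ vanish on $\cN$.}

Call $\sigma\in\mathbb R$ \emph{admissible} if there is a smooth real function $h$ with
\begin{equation}\label{adm}
Q(\sigma\omega+\partial h)<0\quad\text{on }\cN .
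\end{equation}
The left side is convex in $(\sigma,h)$. The exponent $0$ is admissible: take $h=\log v_0$, where $v_0=C-|z|^2>0$ on $\ovl\Omega$. So the admissible exponents form an open interval $(-b,a)$, with $0<a,b\le\infty$. By convexity, if (\ref{adm}) holds with $\le$, then $-b\le\sigma\le a$.

\begin{prop}\label{p1}
If $\ovl\Omega$ has a Stein neighborhood basis, then $b\ge1$. If it has a strong one, then $b>1$ for a suitable choice of $\rho$.
\end{prop}

The other two propositions hold on every smooth bounded pseudoconvex domain.

\begin{prop}\label{p2}
$a\ge\min\{1,\,b/(n-1)\}$.
\end{prop}

\begin{prop}\label{p3}
If $0<s\le1$ and $2s<a+b$, then all $P_q$ and $N_q$ are bounded on $W^s_{(0,q)}(\Omega)$.
\end{prop}

Theorem~\ref{thm1} follows, since $a+b\ge n/(n-1)$, with strict inequality for a strong basis.

\begin{rem}\label{rem2}
By the formulas of Liu and Yum ([\ref{L}], [\ref{Y2}]; see also [\ref{AY}]), the Diederich--Forn{\ae}ss index of $\Omega$ is $a/(1+a)$, and if $b>1$ the Steinness index is $b/(b-1)$. Thus a Stein neighborhood basis forces the Diederich--Forn{\ae}ss index to be at least $1/n$. These formulas are not used in the proofs.
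\end{rem}

We fix some notation for sections 4 and 5. Given $0<a'<a$ and $0<b'<b$, put $2s=a'+b'$ and choose
$$\gamma_1=-b'\omega+\partial h_1,\qquad\gamma_2=a'\omega+\partial h_2$$
as in (\ref{adm}). Let $\cL_0$ be a smooth Hermitian form on $\ovl\Omega$, positive definite in $\Omega$, that equals $\cL(z^*,Z)+\rho(z)^2|Z|^2$ near $b\Omega$. Here $z^*$ is the nearest boundary point. By compactness,
\begin{equation}\label{gam}
Q(\gamma_i)\le-c|Z|^2+C\cL_0\quad\text{on }\ovl\Omega\times\C^n,\qquad i=1,2 .
\end{equation}
\medskip

\centerline{3. FROM STEIN NEIGHBORHOODS TO ADMISSIBLE EXPONENTS}
\medskip

We first express (\ref{adm}) as superharmonicity along the conormal bundle. For $(p,Z)\in\cN$ and $\tau>0$ put $\tau(\zeta)=\tau\exp(-2\re(\zeta\omega(Z))-|\zeta|^2D\omega(Z))$. For a function $F(z,\tau)$ put
$$\Delta_ZF(p,\tau)=\partial_\zeta\partial_{\bar\zeta}F(p+\zeta Z,\tau(\zeta))\big|_{\zeta=0}.$$
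This operator commutes with dilations of $\tau$, and
\begin{equation}\label{hom}
\Delta_Z(\tau^{-\sigma}e^h)=\tau^{-\sigma}e^h\,Q(\sigma\omega+\partial h)(Z).
\end{equation}
Identify $\partial\rho$ with $(\rho_1,\dots,\rho_n)$. By (\ref{lag}), the curve $x(\zeta)=(p+\zeta Z,\tau(\zeta)\partial\rho(p+\zeta Z))$ in $\C^{2n}$ satisfies $x_{\bar\zeta}(0)=x_{\zeta\bar\zeta}(0)=0$. Call $\zeta\mapsto x(0)+\zeta x_\zeta(0)$ a \emph{null line}. If $V$ is smooth and $F(z,\tau)=V(z,\tau\partial\rho(z))$, it follows that
\begin{equation}\label{line}
\Delta_ZF(p,\tau)=\partial_\zeta\partial_{\bar\zeta}V(x(0)+\zeta x_\zeta(0))\big|_{\zeta=0}.
\end{equation}

Write points of $\C^{2n}$ as $x=(p,\xi)$, with $p$ near $b\Omega$ and $\xi\ne0$. Let $\Sigma_I=\{(p,\tau\partial\rho(p)):p\in b\Omega,\ \tau\in I\}$. Call a line $x(\zeta)=(p+\zeta Z,\xi+\zeta\dot\xi)$ \emph{tame} if $|\dot\xi|<C_1|\xi||Z|$, where $C_1$ is so large that all null lines are tame. With $\xi\cdot X=\sum\xi_jX_j$, set
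$$K(p,\xi)=\{X\in\C^n:\ \xi\cdot X=1,\ |\xi||X|\le te^{t|p|^2}\}.$$
These compact sets substitute for a holomorphic transversal vector field. Analytic multifunctions are used in a similar spirit in [\ref{BR}].

\begin{lem}\label{l1}
For all sufficiently large $t$ the following holds. If $x(\zeta)$ is a tame line, then every $X_0\in K(x(0))$ is the value at $0$ of a holomorphic germ $X(\zeta)\in K(x(\zeta))$.
\end{lem}

\begin{proof}
We may assume $|\xi|=|Z|=1$. For a polynomial $g$ with $g(0)=0$ put
$$X(\zeta)=e^{g(\zeta)}(X_0+c(\zeta)\bar\xi),\qquad c(\zeta)=\frac{e^{-g(\zeta)}-\xi(\zeta)\cdot X_0}{\xi(\zeta)\cdot\bar\xi}.$$
Then $X(0)=X_0$ and $\xi(\zeta)\cdot X(\zeta)=1$. If $|X_0|<te^{t|p|^2}$, take $g=0$. Otherwise $|X_0|\ge t\ge2$. Let $\psi(\zeta)=\log|X(\zeta)|^2+\log|\xi(\zeta)|^2-2t|p(\zeta)|^2$. Since $c'(0)=-g'(0)-\dot\xi\cdot X_0$, we have $\psi_\zeta(0)=(1-|X_0|^{-2})g'(0)+O(t)$. Choose $g'(0)=O(t)$ to make this zero. Then choose $g''(0)$, which enters with the same coefficient, to make $\psi_{\zeta\zeta}(0)=0$. Now
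$$\psi_{\zeta\bar\zeta}(0)\le|c'(0)|^2|X_0|^{-2}+C_1^2-2t\le C-2t,$$
with $C$ independent of $t$. For large $t$, $\psi$ has a local maximum at $0$.
\end{proof}

To prove Proposition~\ref{p1}, fix $0<\sigma<1$ and an angle $\theta\in(\pi/2,\pi)$ with $\sigma\theta<\pi/2$. For $x\in\Sigma_{\{1\}}$ and $X\in K(x)$ we have $\rho(p+WX)=2\re W+O(|W|^2)$. Hence there is $r_0>0$ such that $|W|\le r_0$ and $p+WX\notin\ovl\Omega$ imply
\begin{equation}\label{sector}
W\ne0,\qquad|\arg W|<\theta .
\end{equation}
Take $r_1>0$ so small that $r_1^\sigma<(r_0/2)^\sigma\cos\sigma\theta$ and that all the points $p+r_1X$ lie outside $\ovl\Omega$. They form a compact set. Choose a Stein neighborhood $\Omega'$ of $\ovl\Omega$ whose closure misses this set, and define
$$V(x)=\min\{\re W^\sigma:\ |W|\le r_0,\ X\in K(x),\ p+WX\notin\Omega'\}.$$
By compactness, for all $x$ in a neighborhood of $\Sigma_{\{1\}}$ in $\C^{2n}$, every competing $W$ satisfies (\ref{sector}), and $W=r_1$ competes for every $X\in K(x)$. So $V$ is positive, bounded and lower semicontinuous, and minimizers have $|W|<r_0/2$. It follows that $V(p,r\xi)=r^\sigma V(p,\xi)$ for $r$ near $1$.

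We claim that $V$ is superharmonic on tame lines. Let $(W_0,X_0)$ be a minimizer at $x(0)$, and extend $X_0$ by Lemma~\ref{l1}. The set $A=\{(\zeta,W):p(\zeta)+WX(\zeta)\notin\Omega'\}$ has pseudoconvex complement. So plurisubharmonic functions obey the local maximum principle on $A$ ([\ref{Sl}]). Apply it on $A\cap\{|\zeta|\le\vp,\ |W|\le r_0\}$ to $k(\zeta)-\re W^\sigma$, where $k$ is a harmonic polynomial. The maximum is not attained where $|W|=r_0$, so it is attained where $|\zeta|=\vp$. Thus
$$V_X(\zeta)=\min\{\re W^\sigma:(\zeta,W)\in A,\ |W|\le r_0\}$$
satisfies the super-mean-value inequality at $0$. Since $V(x(\zeta))\le V_X(\zeta)$, with equality at $0$, so does $V$. Tameness is an open condition, so the claim follows.

Now average $V(p+p',g\xi)$ against a smooth bump function of $(p',g)\in\C^n\times GL_n(\C)$ supported near $(0,I)$. The result is smooth and positive, homogeneous of degree $\sigma$ in $\xi$, and superharmonic near $0$ on the null lines through $\Sigma_{\{1\}}$. By (\ref{hom}) and (\ref{line}), the weak form of (\ref{adm}) holds for $-\sigma$. So $b\ge\sigma$ for every $\sigma<1$.

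If the basis is strong, then by [\ref{Sa}], Theorem~1, we may choose $\rho$ so that $\rho''(Z)\ge c\rho|Z|^2$ at points just outside $\Omega$ whenever $\rho'(Z)=0$. Approach a point of $\cN$ along the outer normal, with $Z$ varying smoothly and $\rho'(Z)=0$. Since $\cL=O(\rho^2)$ there, we obtain $D\omega-|\omega|^2\ge c$ on $\cN$. So $-1$ is admissible, and Proposition~\ref{p1} is proved.
\bigskip

\centerline{4. A MONGE--AMP\`ERE ESTIMATE}
\medskip

Put $\delta=-\rho$, and let $a',b',s$ be as at the end of section~2. The dimension enters through the next lemma. Its last step is modeled on B{\l}ocki's iterated integration by parts [\ref{Bl}].

\begin{lem}\label{l2}
There are a bounded function $\phi>0$ on $\Omega$, with $-\phi$ plurisubharmonic, and a constant $C$, such that
\begin{equation}\label{MA}
\int_\Omega\phi^{2s+n+1}\delta^{-2s-2}\,d\delta\wedge d^c\delta\wedge(dd^c\psi)^{n-1}\le C
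\end{equation}
for all smooth plurisubharmonic $\psi$ on $\Omega$ with $-1\le\psi\le0$.
\end{lem}

\begin{proof}
Let $\beta=\partial\log\delta-\omega$. Direct computation gives
$$Q(\beta)=-\cL/\delta+C_0\,\delta\,|\beta+\omega|^2 .$$
The normal derivative of $\cL$ vanishes on $\cN$, so on $b\Omega$ its modulus is at most $\vp|Z|^2+C_\vp\cL$. Hence $\cL\ge\frac12\cL_0-C\vp\delta|Z|^2$ close enough to $b\Omega$. It follows that for each $\vp>0$ there is a compact $E\subset\Omega$ with
\begin{equation}\label{beta}
Q(\beta)\le\vp(|\beta|^2+|Z|^2)-\vp^{-1}\cL_0+C_\vp1_E|Z|^2\quad\text{on }\Omega .
\end{equation}

Exhaust $\Omega$ by an increasing sequence of smooth strictly pseudoconvex domains $\Omega''\Subset\Omega$. By [\ref{CKNS}] there is a plurisubharmonic $u\in C^\infty(\ovl{\Omega''})$ with $\det(u_{j\bar k})=\delta^{2s}$ and $u=0$ on $b\Omega''$. By the comparison principle, the functions $-u$ are uniformly bounded and increase with $\Omega''$. Their limit will be $\phi$. By monotone convergence it suffices to prove (\ref{MA}) on $\Omega''$ for $\phi=-u$, with a uniform constant.

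Let $m\ge2s+2$, and put
$$\alpha=\frac m{2s+2}\,\partial\log\phi,\qquad y=(1+s)\alpha-s\beta,\qquad w=\phi^m\delta^{-2s}e^{h_1-h_2}.$$
Then $(2s+2)Q(\alpha)\ge-mu''/\phi$ and $\partial\log w=2y+\gamma_1-\gamma_2$. Expanding squares gives
\begin{align*}
Q(y)&=(1+s)Q(\alpha)-sQ(\beta)+s(1+s)|\alpha-\beta|^2,\\
w^{-1}D\big(w(2y-\gamma_1-\gamma_2)\big)&=2Q(y)-Q(\gamma_1)-Q(\gamma_2)+2|y-\gamma_2|^2 .
\end{align*}
The sum $|\alpha-\beta|^2+|y-\gamma_2|^2+|Z|^2$ dominates $|\alpha|^2+|\beta|^2$. So (\ref{gam}) and (\ref{beta}), with $\vp$ small, yield
$$D\big(w(2y-\gamma_1-\gamma_2)\big)\ge cw\big(|Z|^2+|\partial\log\phi|^2+|\partial\log\delta|^2\big)-mw\,u''/\phi-C1_Ew|Z|^2 .$$
Regard both sides as $(1,1)$-forms, multiply by a smooth closed positive $(n-1,n-1)$-form $S$, and integrate over $\Omega''$. The left side gives zero by Stokes' theorem, since $m>2$.

For $Y=\phi^{m/2}\delta^{-s}$, integrating $Y^2dd^ce^\psi\wedge S$ by parts and using Cauchy--Schwarz gives $\int Y^2dd^c\psi\wedge S\le e\int dY\wedge d^cY\wedge S$. Consequently
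\begin{multline*}
\int\phi^m\delta^{-2s}\big(dd^c\psi+\delta^{-2}d\delta\wedge d^c\delta\big)\wedge S\\
\le C\int\phi^{m-1}\delta^{-2s}dd^cu\wedge S+C\int_Edd^c|z|^2\wedge S .
\end{multline*}
Apply this for $j=1,\dots,n$ with $S=(dd^cu)^{n-j}\wedge(dd^c\psi)^{j-1}$ and $m=2s+j+1$. The integral over $E$ is bounded by the Chern--Levine--Nirenberg inequality. The first integral on the right is bounded for $j=1$ by the choice of $u$, and for $j>1$ by the preceding step. The step $j=n$ gives (\ref{MA}).
\end{proof}

Suppose now that Proposition~\ref{p2} is false. Then $a<1$, and we can fix $b'$ with $(n-1)a<b'<b$. Take $a'$ so close to $a$ that there is $a''$ with
\begin{equation}\label{app}
a<a''<a'+\frac{b'-(n-1)a'}{2s+n+1}=\frac{2s+(2s+1)a'}{2s+n+1}.
\end{equation}
We shall produce an admissible exponent larger than $a$.

Let $V_2(p,\xi)=(|\xi|/|\partial\rho(p)|)^{-a'}e^{h_2(p)}$. By (\ref{hom}) and (\ref{line}), $V_2$ is strictly superharmonic near $0$ on null lines, and hence on nearby lines. Define
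$$V(x)=\min\{\phi(p-WX):\ X\in K(x),\ |W-1|\le e^{-V_2(x)}|W+1|\}.$$
Let $x=(p,\tau\partial\rho(p))$ with $p\in b\Omega$ and $\tau$ large. The condition on $W$ implies $\re W\ge c\tau^{-a'}(1+|W|^2)$. Since $a'<1$,
$$\rho(p-WX)\le-2\tau^{-1}\re W+C\tau^{-2}|W|^2<0\qquad(\tau\ge\tau_0).$$
So for each $R>\tau_0$, $V$ is defined, positive and lower semicontinuous near $\Sigma_{[\tau_0,3R]}$.

The function $V$ is superharmonic on every tame line on which $V_2$ is strictly superharmonic. To see this, let $(W_0,X_0)$ be a minimizer at $x(0)$. Extend $X_0$ by Lemma~\ref{l1}. Take a polynomial $g$ with $g(0)=0$ and $\re g\ge V_2(x(\zeta))-V_2(x(0))$ near $0$, and extend $W_0$ by $\frac{W-1}{W+1}=e^{-g}\frac{W_0-1}{W_0+1}$. Then $V(x(\zeta))$ is at most the superharmonic function $\phi(p(\zeta)-W(\zeta)X(\zeta))$, with equality at $0$.

Next we bound $V$ at $x=(p,\tau\partial\rho(p))$. Let $z'$ be the complex tangential component of $z-p$, and let $W=\tau\partial\rho(p)\cdot(p-z)$. Consider the box
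$$|z'|<1/\tau,\qquad1<\im W<2,\qquad C_2\tau^{-a'}<\re W<2C_2\tau^{-a'}.$$
If $t$, $C_2$ and then $\tau_0$ are large, each point of the box competes in the definition of $V(x)$, with strict inequalities. It therefore also competes for nearby $x$. On the box, $\delta\approx\tau^{-1-a'}$. Take
$$\psi=(8\log\tau)^{-1}\log(|z'|^2+\tau^{-2})-\tfrac12 .$$
The measure $d\delta\wedge d^c\delta\wedge(dd^c\psi)^{n-1}$ gives the box mass at least $c(\log\tau)^{1-n}\tau^{-2-a'}$. By (\ref{MA}), the box contains a point where
$$\phi^{2s+n+1}\le C(\log\tau)^{n-1}\tau^{-2s-(2s+1)a'} .$$
By (\ref{app}), $V\le C|\xi|^{-a''}$ near $\Sigma_{[\tau_0,3R]}$, with $C$ independent of $R$.

Let $c_0>0$ be a lower bound for $V$ near $\Sigma_{[\tau_0,3\tau_0]}$. Mollify $\min(V,c_0)$ at a small scale depending on $R$, evaluate at $(z,\tau\partial\rho(z))$, and extend by $c_0$ to small $\tau$. We get a smooth $F>0$ near $b\Omega\times(0,3R]$ with
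$$\Delta_ZF\le0,\qquad F=c_0\ \text{ for }\tau\le2\tau_0,\qquad F\le C\tau^{-a''}.$$
Choose $\theta<1$ and $\sigma$ with $a<\sigma<\theta a''$, and put $f=F^\theta v_0^{1-\theta}$. Along the curves that define $\Delta_Z$,
$$\frac{\Delta_Zf}f=\theta\frac{\Delta_ZF}F-\frac{1-\theta}{v_0}-\theta(1-\theta)\Big|\partial_\zeta\log\frac F{v_0}\Big|^2\le-c\,(1+|\partial_\zeta\log f|^2),$$
with $c$ independent of $R$. Let $\chi=\chi(\tau/R)$ be a cutoff equal to $1$ for $\tau\le R$ and to $0$ for $\tau\ge2R$. Then $\Delta_Z(\chi^2f)\le-cf$ for $\tau\le R$, and $\Delta_Z(\chi^2f)\le Cf\le CR^{-\theta a''}$ for $R\le\tau\le2R$. The function
$$\int_0^\infty(\chi^2f)(z,r\tau)\,r^{\sigma-1}dr$$
has the form $\tau^{-\sigma}e^{h(z)}$. At $\tau=1$, $\Delta_Z$ of it is at most $-c+CR^{\sigma-\theta a''}$, which is negative for large $R$. By (\ref{hom}), $\sigma>a$ is admissible. This contradiction proves Proposition~\ref{p2}.
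\bigskip

\centerline{5. SOBOLEV ESTIMATES FROM TWO WEIGHTS}
\medskip

To prove Proposition~\ref{p3}, choose $a',b'$ with $a'+b'=2s\le2$. We use the two forms $\gamma_1,\gamma_2$ simultaneously. The models are the one-weight argument of [\ref{BC}] and the construction of Hardy weights from two supersolutions in [\ref{DFP}].

We work with $(0,q)$-forms of all degrees. Let $\cD=\operatorname{dom}\db\cap\operatorname{dom}\db^*$, with graph norm $\|\cdot\|_\cD$. Let $\Pi$ be a smooth Hermitian matrix function that, near $b\Omega$, projects a form onto its normal part. Let $A_0$ be the formally self-adjoint part of $\nu-\bar\nu$, acting on coefficients, and put $A=A_0-[\Pi,[\Pi,A_0]]$. Then $A$ commutes with $\Pi$ near $b\Omega$. It generates a unitary group $e^{itA}$, given by the flow of a real tangential field followed by a smooth matrix. The norm of this group on $C^2(\ovl\Omega)$ grows at most exponentially.

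Put $\Lambda=(\mu^2+A^2)^{1/2}$, with $\mu$ large. Let $\cD_0$ consist of the forms $B\in\cD$ such that $A^jB\in C^2(\ovl\Omega)$ for all $j\ge0$. It is dense in $\cD$. By Fourier inversion, it is preserved by all $\Lambda^r$ and by $(A\pm iy)^{-1}$ for $y\ge\mu$. Smooth matrices are bounded for each norm $\|\Lambda^r\cdot\|$, uniformly in $\mu$: commute for integer $r\ge0$, then interpolate and dualize.

Fix $t\ge0$ and let $d=e^{-t|z|^2/2}\,\db\,e^{t|z|^2/2}$. Write $\gamma\ip{}$ for the adjoint of $\bar\gamma\wedge{}$. The letter $E$ denotes any operator that satisfies, with $C$ independent of $\mu$,
$$\|EB\|\le C\mu^{-1/2}\|B\|_\cD+C\mu\|\Lambda^{-1}B\| .$$

\begin{lem}\label{l3}
Let $G=e^k\Lambda^re^{k'}$, with $k,k'$ smooth and real and $|r|\le1$. Put $\gamma=-r\omega+\partial(k+k')$. Then, on $\cD_0$,
$$GdG^{-1}=d-\bar\gamma\wedge{}+E,\qquad G^{-1}d^*G=d^*-\gamma\ip{}+E .$$
Moreover $\|B\|_1\le C(\|B\|_\cD+\|AB\|)$ on $\cD_0$, and $\Lambda^{-1}:\cD\to L^2$ is compact.
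\end{lem}

\begin{proof}
Let $\nabla$ be a finite list of first order operators that includes the identity, all partial derivatives, and the operators occurring below. Then $[\nabla,A]=M\nabla$ for a smooth matrix $M$. Let $R=(A\pm iy)^{-1}$ and $\tilde R=(A+M\pm iy)^{-1}$, where $y\ge\mu$. Then $\nabla R=\tilde R\nabla$, and
$$\tilde R=R-R^2M+\mathcal E,\qquad\mathcal E=RMRM\tilde R-R^2[A,M]R .$$
Since $\|\Lambda^\theta R\|\le y^{\theta-1}$ for $0\le\theta\le1$, we have $\|\Lambda^r\mathcal E\Lambda\|\le Cy^{r-2}$. Insert this in the formula
$$\Lambda^{-r}=\mu^{-r}+\frac{\sin(\pi r/2)}\pi\int_\mu^\infty(y^2-\mu^2)^{-r/2}\Big(\frac i{A+iy}-\frac i{A-iy}-\frac2y\Big)dy .$$
The result is
\begin{equation}\label{comm}
\Lambda^r\nabla\Lambda^{-r}B=\nabla B-rA\Lambda^{-2}[\nabla,A]B+O\big(\mu^{-1}\|\Lambda^{-1}\nabla B\|\big).
\end{equation}

Call an operator \emph{benign} if it is a combination, with smooth matrix coefficients, of $1$, the $\partial/\partial\bar z_j$, the $(\partial/\partial z_j)\Pi$, and $(1,0)$-fields $L$ tangent to $b\Omega$. Every first order operator is a benign one plus a matrix times $A$. The first three kinds are bounded from $\cD$ to $L^2$ by the basic estimate. For the last kind, integration by parts gives
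$$\|LB\|^2\le\|\bar LB\|^2+C\|B\|_1\|B\| .$$
This proves the bound for $\|B\|_1$.

Let $X=\|\Lambda^{-1}\nabla B\|$, and let $Y$ be the sum of $\|\Lambda^{-1}TB\|$ over a finite set of generators $T$ of the benign operators. By (\ref{comm}), $\|[\nabla,\Lambda^{-1}]B\|\le CX/\mu$. The last display, applied to $\Lambda^{-1}B$, gives
$$Y\le C\mu^{-1}(\|B\|_\cD+X)+C(\mu^{-1}X\|B\|)^{1/2},\qquad\text{while}\quad X\le C(Y+\|B\|).$$
For large $\mu$ we get $X\le C\|B\|_\cD$ and $Y\le C\mu^{-1/2}\|B\|_\cD$. In particular $\Lambda^{-1}$ maps $\cD$ into $W^1$, which gives the compactness.

On $b\Omega$ we have $\partial\rho([\bar L,\nu-\bar\nu])=-\ovl{\omega(L)}$ for every $(1,0)$-field $L$, and $\partial\rho([L,\nu-\bar\nu])=-\omega(L)$ if $L\rho=0$ near $b\Omega$. Write $\db$ and $\db^*$ in a special boundary frame. The normal derivative in $\db^*$ acts only on the normal part, and $A$ commutes with $\Pi$, so this term contributes a benign commutator. Thus, modulo benign operators,
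$$[\db,A]\equiv-A\,\bar\omega\wedge{},\qquad[\db^*,A]\equiv A\,\omega\ip{} .$$
This remains true if terms of order zero are added to $\db$ or $\db^*$. The formulas now follow from (\ref{comm}), the bounds for $X$ and $Y$, and $A^2\Lambda^{-2}=1-\mu^2\Lambda^{-2}$.
\end{proof}

We extend the conjugated operators to $\cD$ by continuity. Put $\gamma_\pm=(\gamma_1\pm\gamma_2)/2$ and
$$G_+=e^{h_2/2}\Lambda^{(b'-a')/2}e^{h_1/2},\qquad G_-=e^{h_1/2}\Lambda^se^{-h_2/2}.$$
By Lemma~\ref{l3}, $G_+dG_+^{-1}=d-\bar\gamma_+\wedge{}+E$, and
$$J:=G_-^{-1}d^*G_-=d^*-\gamma_-\ip{}+E,\qquad J':=G_-^*d^*(G_-^*)^{-1}=d^*+\gamma_-\ip{}+E .$$
Fix $0\le q\le n-1$. Let $\mathcal Z$ be the closed subspace of $(0,q+1)$-forms $B\in\cD$ with $G_+dG_+^{-1}B=0$. Let $\mathcal K_t$ and $\mathcal R_t$ be the kernel of $d$ and the range of $d^*$ in $L^2_{(0,q)}$. They are orthogonal complements.

\begin{lem}\label{l4}
If $\mu$ is large, then:

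{\rm(i)} $c\|B\|_\cD^2\le\re(JB,J'B)+\|KB\|^2$ for $B\in\mathcal Z$, where $K$ is a compact operator from $\cD$ to a Hilbert space;

{\rm(ii)} $G_-^{-1}\mathcal R_t\subset J\mathcal Z$.
\end{lem}

\begin{proof}
(i) For increasing multi-indices $I$ of length $q$ let $Z_I=(B_{jI})_{j=1}^n$, so that $|\gamma\ip B|^2=\sum_I|\gamma(Z_I)|^2$. The Morrey--Kohn--H\"ormander formula gives, for any smooth $(1,0)$-form $\gamma$,
$$\|(d-\bar\gamma\wedge{})B\|^2+\|(d^*-\gamma\ip{})B\|^2\ge\sum_I\int_\Omega\big(t|Z_I|^2-2D\gamma(Z_I)\big).$$
(The usual proof does not require $\gamma$ to be exact. It uses only the commutators of $\partial/\partial z_j+\gamma_j$ with $\partial/\partial\bar z_k-\bar\gamma_k$.) Take $\gamma=\gamma_+$. The left side is at most $\|EB\|^2+2\|d^*B\|^2+2\|\gamma_+\ip B\|^2$. On the right use (\ref{gam}) and $|\gamma_1|^2+|\gamma_2|^2=2|\gamma_+|^2+2|\gamma_-|^2$. We obtain
\begin{equation}\label{hardy}
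\|d^*B\|^2-\|\gamma_-\ip B\|^2\ge c\|B\|^2-\|EB\|^2-C\sum_I\int_\Omega\cL_0(z,Z_I).
\end{equation}
On $\mathcal Z$ we have $\|B\|_\cD\le C(\|d^*B\|+\|B\|+\|EB\|)$. So, after changing constants, we may replace $\|B\|$ by $\|B\|_\cD$ in (\ref{hardy}). The left side of (\ref{hardy}) equals $\re(JB,J'B)+O(\|EB\|\|B\|_\cD)$.

Let $F_I$ be the matrix of $\cL_0$ applied to $Z_I$. On $b\Omega$, $|F_I|^2\le C\rho''(Z_I)$. So the basic estimate gives
$$\|F_I\|_{1/2}\le C(\|F_I\|_{L^2(b\Omega)}+\|\Delta F_I\|_{-1})\le C\|B\|_\cD .$$
Hence $B\mapsto F_I\in L^2$ is compact. Since $\int\cL_0(z,Z_I)\le\|F_I\|\|B\|$, (i) follows for large $\mu$.

(ii) Let $u=d^*\beta\in\mathcal R_t$. Put $G_0=\Lambda^{b'/2}e^{h_1/2}$, $d_0=G_0dG_0^{-1}$ and $d_0^\dagger=(G_0^*)^{-1}d^*G_0^*$. Let $B_0$ be the orthogonal projection of $(G_0^*)^{-1}\beta$ onto the closed subspace $\{B\in L^2_{(0,q+1)}:dG_0^{-1}B=0\}$. For $\varphi\in\cD_0$,
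$$(B_0,d_0\varphi)=(\beta,dG_0^{-1}\varphi)=((G_0^*)^{-1}u,\varphi),\qquad(B_0,d_0^\dagger\varphi)=0 .$$
The operator $d_0+d_0^\dagger$ is symmetric. By Lemma~\ref{l3} it is a perturbation of the self-adjoint operator $\db+\db^*$ with relative bound less than one. By the Kato--Rellich theorem it is self-adjoint on $\cD$, with core $\cD_0$. Hence $B_0\in\cD$. Comparing degrees, we find $d_0B_0=0$ and $d_0^\dagger B_0=(G_0^*)^{-1}u$.

The operator $H=e^{h_2/2}\Lambda^{-a'/2}$ is bounded on $\cD$, by Lemma~\ref{l3}. It satisfies $G_+=HG_0$ and $G_-H=G_0^*$. Therefore $G_+dG_+^{-1}H=Hd_0$ and $JH=Hd_0^\dagger$. So $B=HB_0$ lies in $\mathcal Z$, and $JB=G_-^{-1}u$.
\end{proof}

Let $\mathcal X$ and $\mathcal Y$ be the $L^2$-closures of $G_-^{-1}\mathcal K_t$ and $G_-^{-1}\mathcal R_t$. Let $\pi$ be the orthogonal projection onto $\mathcal X^\perp$. Since $J'B\perp\mathcal X$, part (i) gives $\|B\|_\cD\le C(\|\pi JB\|+\|KB\|)$ on $\mathcal Z$. So $\pi J(\mathcal Z\cap J^{-1}\mathcal Y)$ is closed. By (ii) it is dense in $\pi\mathcal Y$. Hence $\pi\mathcal Y$ is closed, and so is $\mathcal X+\mathcal Y$.

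It follows that $\mathcal X^\perp+\mathcal Y^\perp$ is closed ([\ref{Ka}], Theorem IV.4.8). Now $\mathcal X^\perp=G_-^*(\mathcal R_t\cap\operatorname{dom}\Lambda^s)$ and $\mathcal Y^\perp=G_-^*(\mathcal K_t\cap\operatorname{dom}\Lambda^s)$, and these spaces intersect trivially. The open mapping theorem gives
\begin{equation}\label{tang}
\|\Lambda^su\|\le C\|\Lambda^sf\|\le C\|f\|_s
\end{equation}
whenever $f=h+u$ with $h\in\mathcal K_t\cap W^s$ and $u\in\mathcal R_t\cap W^s$.

We upgrade this to $\|u\|_s\le C\|f\|_s$. For $\lambda\ge\mu$ let $S_\lambda=\lambda(\lambda^2+A^2)^{-1/2}$. Lemma~\ref{l3}, with $\lambda$ in place of $\mu$, gives $\|S_\lambda B\|_1\le C(\|B\|_\cD+\|AS_\lambda B\|)$ on $\cD$, uniformly in $\lambda$. Split $f=f_0+f_1$ with $f_1\in W^1$, and let $u_i$ be the projection of $f_i$ onto $\mathcal R_t$. Then $\|u_0\|\le\|f_0\|$ and $\|u_1\|_\cD\le C\|f_1\|_1$. Write $u=S_\lambda u_1+[(1-S_\lambda)u+S_\lambda u_0]$. For Peetre's functional $\mathsf K$ of the pair $(L^2,W^1)$, this yields
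$$\mathsf K(1/\lambda,u)\le C\,\mathsf K(1/\lambda,f)+C\|\min(1,|A|/\lambda)u\| .$$
If $s<1$, square, integrate against $\lambda^{2s-1}d\lambda$, and use (\ref{tang}). If $s=1$, take $f_0=0$ and let $\lambda\to\infty$. In both cases $\|u\|_s\le C\|f\|_s$.

We have shown that for every $t\ge0$ the map
$$(\mathcal K_0\cap W^s)\times(\mathcal R_0\cap W^s)\to W^s_{(0,q)},\qquad(h,u)\mapsto e^{-t|z|^2/2}h+e^{t|z|^2/2}u,$$
is bounded below. It depends continuously on $t$ in norm. For large $t$ it is onto, because the projection onto $\ker\db$ for the weight $e^{-t|z|^2}$ is then bounded on $W^1$ ([\ref{K1}]), and hence on $W^s$. By the method of continuity it is onto for $t=0$. So every $P_q$ is bounded on $W^s$.

Finally, boundedness of $P_{q-1}$, $P_q$ and $P_{q+1}$ on $W^s$ implies that of $N_q$. Indeed, [\ref{BS1}] expresses $N_q$ in terms of these projections and Kohn's weighted operators. This proves Proposition~\ref{p3}, and with it Theorem~\ref{thm1}.
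\bigskip

\centerline{6. SHARPNESS}
\medskip

\begin{thm}\label{thm2}
Let $n\ge2$ and $s>n/(2n-2)$. There is a smooth bounded pseudoconvex domain $\Omega\subset\C^n$ such that $\ovl\Omega$ has a strong Stein neighborhood basis, but $P_0$ is not bounded on $W^s(\Omega)$.
\end{thm}

\begin{rem}
By [\ref{BS1}], $N_1$ is then unbounded on $W^s_{(0,1)}(\Omega)$ as well. For $n\ge3$ and $s\le1$, Propositions \ref{p1} and \ref{p3} show that these domains have $a<2s-1$. So the bound $1/n$ in Remark~\ref{rem2} is also sharp. For $n=2$ the worm domains show this ([\ref{L}]).
\end{rem}

For $n=2$, take a worm domain with winding slightly less than $\pi$ ([\ref{Ba}], [\ref{Y1}]). Now let $k=n-2\ge1$. By interpolation we may assume $s<1$. We construct a worm-like domain whose boundary contains an immersed Riemann surface that branches like a tree. Let $N$ be a large integer, $\ell=N\log^3N$ and $\lambda=\ell/20$. Terms $o(1)$ refer to $N\to\infty$. Minima of superharmonic functions are understood to be regularized, so that they are smooth.

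\smallskip
\emph{A flat bundle.} Divide the torus $\C/((k+1)\ell\,\mathbb Z+2\pi i\mathbb Z)$, with coordinate $\zeta$, into blocks $|\re\zeta-j\ell|\le\ell/2$, $0\le j\le k$. Remove the disc $|\zeta|\le1$ from block $0$. Remove the points $j\ell$ and $j\ell+\pi i$ from block $j\ge1$. Call the resulting blocks $S_j$, and their union $S$. It is a relatively compact subset of a smooth affine cubic in $\C^2$. In particular it carries a bounded, positive, strictly superharmonic function $v_0$.

For $j\ge1$, the map $\zeta=j\ell+\log\tanh(u/2)$ covers $S_j$ by
$$\tilde S=\{u\in\C:\ e^{-\ell/2}\le|\tanh(u/2)|\le e^{\ell/2}\},$$
with deck group $2\pi i\mathbb Z$. The set $\tilde S$ is the plane with nearly round holes, of radius about $2e^{-\ell/2}$, around the points $m\pi i$. Their boundaries lie over the left end of $S_j$ for even $m$, and over the right end for odd $m$.

Define a bundle $\mathcal F\to S$ with fiber $\C^k$ as follows. Over $S_0$ it is a product. Over $S_j$ it is the quotient of $\tilde S\times\C^k$ by $(u,z)\sim(u+2\pi i,z-e_j)$, where $e_j$ is the $j$-th unit vector. We trivialize it near the two ends by means of the holes at $0$ and $\pi i$. Adjacent blocks are glued by the identity, except that $z$ becomes $z/\lambda$ in passing from $S_0$ to $S_1$. The sets $z=\text{const}$ foliate $\mathcal F$.

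As an affine bundle over an open Riemann surface, $\mathcal F$ is biholomorphic to $S\times\C^k$. The cubic has trivial normal bundle, so $S\times\{|w|<3\}$ embeds in $\C^2$ as a thin tube. Hence $\mathcal F\times\{|w|<3\}$ is biholomorphic to an open subset of $\C^n$, and it suffices to construct $\Omega$ there.

\smallskip
\emph{A Stein open set.} Let $R=(4N+\frac12)\pi$ and $\Gamma=\tilde S\cap\{|u|<R\}$. Call the boundary of the hole at $0$ the \emph{entrance}, and those of the holes at $(2m+1)\pi i$, $0\le m<N$, the \emph{exits}. Delete the boundaries of the other holes from $\Gamma$. Take one copy of $\Gamma$ over $S_1$. To each of its exits attach, along the entrance, a copy over $S_2$, and continue up to $S_k$. This gives a surface $Y$ with one entrance and $N^k$ exits.

Let $\mathcal B$ be the component containing $0$ of $\{z:|\sin\pi z_i|<1/e\text{ for all }i\}$. It lies between the polydiscs of radii $1/10$ and $1/8$. Transport along the leaves maps $Y\times\mathcal B$ into $\mathcal F$. The map is injective, because distinct points of $Y$ over the same $\zeta$ give distinct integer translates of $\mathcal B$. At the exits the fibers are $\mathcal B+m$, $m\in\{0,\dots,N-1\}^k$.

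On $S_0$ let $g_0=\log|1-e^\zeta|-1-4\re\zeta/\ell$. Put $g=\min(g_0,0)$ for $\re\zeta\le-\ell/8$, and $g=\min(g_0,\ell/4)$ otherwise. Then $g$ is superharmonic and $g\ge-2$. It equals $0$ near the left end and $\ell/4$ near the right end. Let $U\subset\mathcal F$ be the union of the image of $Y\times\mathcal B$ and
$$\{\zeta\in\operatorname{int}S_0,\ z\in\lambda\mathcal B,\ \log|\sin\pi z_i|<g(\zeta)-1\text{ for all }i\}.$$
Near the right end of $S_0$ the fiber is $\lambda\mathcal B$, which matches the entrance of $Y\times\mathcal B$. Near the left end it is $\lambda\mathcal B\cap(\mathcal B+\mathbb Z^k)$, and the exit fibers are among its components. So $U$ is open and locally pseudoconvex in $\mathcal F$. Therefore it is Stein.

\smallskip
\emph{Two superharmonic functions.} The function $g+3$ grows across $S_0$ by a factor larger than $\lambda$. Choose $\vartheta\in(0,1)$ so that $(g+3)^\vartheta$ grows by exactly $\lambda$. Let $v_2=(g+3)^\vartheta v_0^{1-\vartheta}$ on $S_0$, and $v_2=3^\vartheta v_0^{1-\vartheta}$ on the other blocks. On each block $v_2$ is strictly superharmonic. The functions $\psi_i=-\im z_i/v_2$, $1\le i\le k$, are well defined and smooth on $\mathcal F$.

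On $\Gamma$ consider the positive harmonic function
$$\log\frac{2R}{|u|}+\frac{16\log R}\ell\sum_{m=0}^{N-1}\log\frac{2R}{|u-(2m+1)\pi i|}.$$
It is less than $2\log R$ on the unit circles around the entrance and the exits. Replace it by its minimum with $\ell/4$ inside the first circle, and by its minimum with $2\log R$ inside the others. The result is superharmonic. It equals $\ell/4$ near the entrance and $2\log R$ near the exits.

Use this function on each copy of $\Gamma$, use $g(-\zeta)+3$ on $S_0$, and multiply by constants to match the ends. Each block contributes a decrease by a factor $N^{1+o(1)}$. We obtain a multivalued function $v_1>0$ on $U$, with $-v_1$ plurisubharmonic. On each circuit in the direction of increasing $\re\zeta$ it is multiplied by
$$\kappa=N^{-(k+1)+o(1)}.$$
By the Behnke--Stein theorem, a holomorphic $1$-form on $S$ can be given arbitrary periods. So there is a multivalued holomorphic function $x+i\theta$ on $S$ such that $\theta$ and $x-\frac{\log(1/\kappa)}{(k+1)\ell}\re\zeta$ are single valued. Then $e^xv_1$ is single valued on $U$.

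\smallskip
\emph{The leaf.} Let $z^0\in\mathbb R^k$, with $|z^0_i|\le1/100$. Let $\hat M$ be the leaf of $U$ through the entrance of $Y\times\{z^0\}$. It contains a copy of $Y$. Each exit is followed by a full copy of $S_0$, and then by a new copy of $Y$ at the point $(z^0+m)/\lambda$, which satisfies the same bounds. So $\hat M$ contains a tree with $N^{kj}$ copies of $Y$ in generation $j$.

The holonomy maps have the form $z\mapsto\lambda^{-j}z+c$, where $j$ counts circuits, and they form a countable group. Choose $z^0$ so that no element other than the identity fixes it. Then all the copies are distinct, $\hat M$ has trivial holonomy, and $x$ is single valued on $\hat M$.

Trim the tree as follows. In each $S_0$ require $|\zeta|\ge3/2$. In each $\Gamma$ require $|u|\le R-1$, and enlarge the holes other than the entrance and the exits to radius $e^{-\ell/4}$. The trimmed tree lies in a compact subset of $U$. Let $\psi_0$ be a smooth strictly plurisubharmonic exhaustion of $U$ that is negative on this set, with $0$ a regular value of $\psi_0|_{\hat M}$. Let $M$ be the component of $\hat M\cap\{\psi_0<0\}$ that contains the trimmed tree. It has smooth nonempty boundary in $\hat M$, and $\ovl M$ is complete for the metric $|d\zeta|$. Let $M'\subset\hat M$ be a connected neighborhood of $\ovl M$ with $\psi_0>0$ on $M'\setminus\ovl M$.

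\smallskip
\emph{The domain.} Let $\chi(t)=e^{-1/t}$ for $t>0$, and $\chi(t)=0$ otherwise. On the compact set $\{\psi_0\le1\}$, at points where $0<\psi_i<1$, we have
$$\psi_i''\ge c\psi_i|d\zeta|^2-C|\psi_i'||d\zeta|,\qquad0\le i\le k .$$
For $i\ge1$ this follows from $(v_2\psi_i)''=0$. Hence
$$e^x(e^{-x}\chi(\psi_i))''\ge\chi''|\psi_i'|^2-C\chi'|\psi_i'||d\zeta|+c\psi_i\chi'|d\zeta|^2 .$$
Since $t\chi''(t)/\chi'(t)\to\infty$ as $t\to0^+$, this is nonnegative on $U_0=\{\max_i\psi_i<t_0\}$ for small $t_0$. Put $\phi=C_3\sum_{i=0}^k\chi(\psi_i)$, with $C_3\chi(t_0)>2$ and with $1$ a regular value of $\phi$. On $U_0\times\C$ define, as in [\ref{DF}],
$$r=|w-e^{i\theta}|^2-1+\phi .$$
With $W=we^{-x-i\theta}$, the function $e^{-x}r=e^x|W|^2-2\re W+e^{-x}\phi$ is locally plurisubharmonic. So is $e^{-x}r-\vp v_1$ for $\vp\ge0$. Thus the sets $\{r/(e^xv_1)<\vp\}$ are smooth, relatively compact and pseudoconvex for small $\vp\ge0$. Let $\Omega$ be the component of $\{r<0\}$ that lies over $M$. Its closure has a strong Stein neighborhood basis.

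\smallskip
\emph{Scaling.} Assume that $P_0$ is bounded on $W^s(\Omega)$. In the manner of [\ref{Ba}], we transfer this to the Bergman projection $P_M$ of $M$. For smooth real $\varphi$ and $\beta\in C_0^\infty(M)$, integration by parts gives
\begin{equation}\label{hor}
\int_M\varphi_{\zeta\bar\zeta}|\beta|^2e^\varphi\le\int_M|\beta_\zeta|^2e^\varphi .
\end{equation}
With $\varphi=-v_0$ this shows that $\partial_\zeta W_0^1(M)$ is closed. So it is the kernel of $P_M$.

Regard $P_0$ as acting on $(n,0)$-forms. Near any compact subset of $M'$ we have coordinates $(\zeta,z,W)$, where the flat coordinate $z$ is now centered on $\hat M$. Substitute $z=\eta\tilde z$ and $W=\vp\tilde W$. Let $\vp\to0$, and then $\eta\to0$. The dilated domains converge almost everywhere to $M\times\mathcal H$, where $\mathcal H=\{\im\tilde z_i>0,\ \re\tilde W>0\}$. They eventually contain each compact subset of it.

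Fix $\sigma\in C_0^\infty(\mathcal H)$ with Bergman projection $P_{\mathcal H}\sigma\ne0$. For $f\in C_0^\infty(M)$ put
$$F=f(\zeta)\sigma(\tilde z,\tilde W)\,d\zeta\wedge d\tilde z\wedge d\tilde W .$$
Let $H$ be an iterated weak limit, along subsequences, of the coefficient of $P_0F$. It is holomorphic and square integrable on $M\times\mathcal H$.

H\"ormander's estimate gives $|(F-P_0F,\Psi)|\le C\|F\|\|\db\Psi\|$. Take $\Psi$ with coefficient $\gamma(\zeta)K(\tilde z,\tilde W)\chi_1(z)\prod_i\chi_2(\im\tilde z_i)$. Here $\gamma\in C_0^\infty(M')$, and $K$ is the Bergman kernel of $\mathcal H$ at a point $y$. The cutoff $\chi_1$ has small support and equals $1$ near $0$. The cutoff $\chi_2$ equals $1$ near $[0,\infty)$ and removes the poles of $K$. The derivatives of $\chi_2$ contribute nothing as $\vp\to0$, since $\phi>0$ on their support. Those of $\chi_1$ contribute nothing as $\eta\to0$. By dominated convergence,
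$$\big|\big(P_{\mathcal H}\sigma(y)f-H(\cdot,y),\gamma\big)_{L^2(M)}\big|\le C\|\gamma_{\bar\zeta}\|_{L^2(M)},$$
with $C$ independent of $\gamma$.

By the Hahn--Banach theorem, $P_{\mathcal H}\sigma(y)f-H(\cdot,y)=\beta_\zeta$ for some $\beta\in L^2(M)$, and the equation holds on $M'$ when both sides are extended by zero. So $\beta\in W^1_{\rm loc}(M')$, and $\beta$ has zero trace on $bM$. By completeness, $\beta\in W_0^1(M)$. We conclude that $H=P_Mf\otimes P_{\mathcal H}\sigma$.

Let $M_j=M\cap\{j<x<j+1\}$, and suppose $f\in C_0^\infty(M_j)$. As $\vp\to0$, the only unbounded first derivatives of $F$ come from $\partial_w=\vp^{-1}e^{-x-i\theta}\partial_{\tilde W}$ and its conjugate. By interpolation,
$$\limsup_{\vp\to0}\vp^s\|F\|_s\le Ce^{-sj}\|f\| .$$
Holomorphic functions satisfy $\||r|^{1-s}\nabla h\|\le C\|h\|_s$. Over $M_i$, with $(\tilde z,\tilde W)$ in a fixed compact ball in $\mathcal H$, we have $|r|\approx\vp e^i$ in the limit. Applying the inequality to $\partial_wP_0F$ and passing to the limit, we get
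$$e^{-si}\|P_Mf\|_{L^2(M_i)}\le Ce^{-sj}\|f\|,$$
with $C$ independent of $i$ and $j$. As $P_M$ is self-adjoint, its norm from $L^2(M_j)$ to $L^2(M_i)$ is at most $Ce^{-s|i-j|}$. Therefore
\begin{equation}\label{decay}
e^{s'x}P_Mf\in L^2(M)\qquad\text{for }0<s'<s\text{ and }f\in C_0^\infty(M').
\end{equation}

\smallskip
\emph{The contradiction.} Choose $f\in C_0^\infty(M')$ with $\re f_{\bar\zeta}\le0$ on $M$, not identically zero there. This is possible because a bump function in $M'\setminus\ovl M$, minus one of equal mass in $M$, is the divergence of a compactly supported field. Write $f-P_Mf=\partial_\zeta\beta_1$ with $\beta_1\in W_0^1(M)$. Then $\beta=\re\beta_1$ is superharmonic and nonzero, and it lies in $W_0^1(M)$. Hence it is positive.

Apply (\ref{hor}) to $\beta_1$, with $\varphi=\min(2s'x,T)-Cv_0$. For a large $C$, independent of $T$, we have $\varphi_{\zeta\bar\zeta}\ge1$. Letting $T\to\infty$ and using (\ref{decay}), we get
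\begin{equation}\label{fin}
\int_M\beta^2e^{2s'x}<\infty .
\end{equation}

We claim that in each block of the tree, the minimum of $\beta$ on each exit is at least $c/\ell$ times its minimum on the entrance, with $c$ independent of $N$. On the trimmed $\Gamma$, the harmonic function
$$\frac1\ell\Big(\log\frac{R-1}{|u|}-\frac{4\log R}\ell\sum_{0<|m|\le4N}\log\frac{2R}{|u-m\pi i|}\Big)$$
is at most $1$ on the entrance, and at most $0$ on the rest of the boundary. It is at least $(\log2-o(1))/\ell$ on the curves $\re\zeta=j\ell+2$ that surround the exits.

In $S_0$, comparison with a linear function of $\re\zeta$ gives a factor $c/\ell$ between the left end and $\re\zeta=-3$. Passing to $\re\zeta=2$ costs an absolute constant. In both cases a linear minorant on the cylinder $j\ell+2\le\re\zeta\le(j+1)\ell-2$ carries the bound to the exit, with a factor $1/2$. This proves the claim.

So $\beta\ge c'(c/\ell)^{(k+1)j}$ on bands of unit width at the $N^{kj}$ entrances of generation $j$. On these bands $e^x\ge c'\kappa^{-j}$. Here $c'>0$ is independent of $j$. By (\ref{fin}), $N^k(c/\ell)^{2k+2}\kappa^{-2s'}<1$. Letting $s'\to s$, we find
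$$s\le\frac{k+2}{2k+2}+o(1)=\frac n{2n-2}+o(1).$$
For large $N$ this is false. Theorem~\ref{thm2} is proved.
\bigskip

\centerline{REFERENCES}

\begin{enumerate}
\item\label{AY} M.~Adachi and J.~Yum: Diederich--Forn{\ae}ss and Steinness indices for abstract CR manifolds, J. Geom. Anal. {\bf 31} (2021); arXiv:2003.01330.

\item\label{Ba} D.~Barrett: Behavior of the Bergman projection on the Diederich--Forn{\ae}ss worm, Acta Math. {\bf 168} (1992), 1--10.

\item\label{BF} E.~Bedford and J.~E.~Forn{\ae}ss: Domains with pseudoconvex neighborhood systems, Invent. Math. {\bf 47} (1978), 1--27.

\item\label{BC} B.~Berndtsson and Ph.~Charpentier: A Sobolev mapping property of the Bergman kernel, Math. Z. {\bf 235} (2000), 1--10.

\item\label{BR} B.~Berndtsson and T.~J.~Ransford: Analytic multifunctions, the $\db$-equation, and a proof of the corona theorem, Pacific J. Math. {\bf 124} (1986), 57--72.

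\item\label{Bl} Z.~B{\l}ocki: Estimates for the complex Monge--Amp\`ere operator, Bull. Polish Acad. Sci. Math. {\bf 41} (1993), 151--157.

\item\label{BS1} H.~P.~Boas and E.~J.~Straube: Equivalence of regularity for the Bergman projection and the $\db$-Neumann operator, Manuscripta Math. {\bf 67} (1990), 25--33.

\item\label{BS2} H.~P.~Boas and E.~J.~Straube: De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\db$-Neumann problem, J. Geom. Anal. {\bf 3} (1993), 225--235.

\item\label{CKNS} L.~Caffarelli, J.~J.~Kohn, L.~Nirenberg and J.~Spruck: The Dirichlet problem for nonlinear second-order elliptic equations II, Comm. Pure Appl. Math. {\bf 38} (1985), 209--252.

\item\label{Ch} M.~Christ: Global $C^\infty$ irregularity of the $\db$-Neumann problem for worm domains, J. Amer. Math. Soc. {\bf 9} (1996), 1171--1185.

\item\label{DFP} B.~Devyver, M.~Fraas and Y.~Pinchover: Optimal Hardy weight for second-order elliptic operator: an answer to a problem of Agmon, J. Funct. Anal. {\bf 266} (2014), 4422--4489.

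\item\label{DF} K.~Diederich and J.~E.~Forn{\ae}ss: Pseudoconvex domains: an example with nontrivial Nebenh\"ulle, Math. Ann. {\bf 225} (1977), 275--292.

\item\label{H} P.~S.~Harrington: Global regularity for the $\db$-Neumann operator and bounded plurisubharmonic exhaustion functions, Adv. Math. {\bf 228} (2011), 2522--2551.

\item\label{Ka} T.~Kato: Perturbation Theory for Linear Operators, 2nd edition, Springer, 1976.

\item\label{K1} J.~J.~Kohn: Global regularity for $\db$ on weakly pseudo-convex manifolds, Trans. Amer. Math. Soc. {\bf 181} (1973), 273--292.

\item\label{K2} J.~J.~Kohn: Quantitative estimates for global regularity, Analysis and Geometry in Several Complex Variables, 97--128, Birkh\"auser, 1999.

\item\label{L} B.~Liu: The Diederich--Forn{\ae}ss index I: for domains of non-trivial index, Adv. Math. {\bf 353} (2019); arXiv:1701.00293.

\item\label{LS} B.~Liu and E.~J.~Straube: Diederich--Forn{\ae}ss index and global regularity in the $\db$-Neumann problem: domains with comparable Levi eigenvalues, arXiv:2207.14197.

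\item\label{PZ} S.~Pinton and G.~Zampieri: The Diederich--Fornaess index and the global regularity of the $\db$-Neumann problem, Math. Z. {\bf 276} (2014); arXiv:1108.3598.

\item\label{Sa} S.~\c{S}ahuto\u{g}lu: Strong Stein neighborhood bases, Complex Var. Elliptic Equ. {\bf 57} (2012); arXiv:0705.0507.

\item\label{Sl} Z.~S{\l}odkowski: Analytic set-valued functions and spectra, Math. Ann. {\bf 256} (1981), 363--386.

\item\label{St} E.~J.~Straube: Good Stein neighborhood bases and regularity of the $\db$-Neumann problem, Illinois J. Math. {\bf 45} (2001), 865--871.

\item\label{St2} E.~J.~Straube: Lectures on the $L^2$-Sobolev Theory of the $\db$-Neumann Problem, European Math. Soc., 2010.

\item\label{Y1} J.~Yum: On the Steinness index, J. Geom. Anal. {\bf 29} (2019); arXiv:1804.04304.

\item\label{Y2} J.~Yum: CR-invariance of the Steinness index, Math. Z. {\bf 297} (2021).

\item\label{Z} Y.~E.~Zeytuncu: Regularity of canonical operators and Nebenh\"ulle: Hartogs domains, arXiv:1308.6196.
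\end{enumerate}

\end{document}
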